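\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\makeatletter\@addtoreset{equation}{section}\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\T{\mathbb{T}}
\def\GG{\mathcal{G}}
\def\QZ{\mathbb{Q}/\mathbb{Z}}
\def\Aut{\mathrm{Aut}}
\def\Gal{\mathrm{Gal}}
\def\Hom{\mathrm{Hom}}
\def\Cr{\mathrm{Cr}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\gr{\mathrm{gr}}
\def\rk{\mathrm{rk}}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{Finitely many series of finite groups in every dimension}
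\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $n$, the finite groups that act faithfully on
rationally connected $n$-folds form finitely many series, each given by one
presentation with integer parameters. All these groups occur as Galois groups
of rationally connected \'etale covers of finitely many affine $n$-folds. As an
application, for fixed $n$ one can decide in polynomial time whether a finite
group admits such an action.
\end{abstract}

\maketitle

\tableofcontents

Varieties are irreducible, and the ground field is $\C$ unless another one is named.

\section{Introduction}
\label{section:intro}

A finite group embeds into the Cremona group $\Cr_n(\C)$ exactly when it acts
faithfully on a rational variety of dimension $n$. The minimal model program
does not detect rationality, so in dimension three and higher one usually works
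with all rationally connected varieties. Serre asked whether some finite group
fails to embed into $\Cr_3(\C)$ (see \cite[Question~6.0]{Serre}). His question
is the starting point of \cite{Pr12} and \cite{ChSh}, and it leads to

\begin{question}
\label{question:main}
Which finite groups act faithfully on rationally connected varieties of
dimension~$n$?
\end{question}

Denote the class of these groups by $\GG_n$. It is closed under taking subgroups
and quotients. The class $\GG_1$ was found by Klein, and $\GG_2$ is described in
\cite{DoIs}. For $n=3$ one knows the simple groups \cite{Pr12}, the quasi-simple
groups \cite{BCDP} and the abelian groups \cite{Lo26}. In each case the answer
is a finite table, whose lines are single groups or series that depend on
integer parameters. A typical example is

\begin{theorem}[{\cite{Bl07}}]
\label{theorem:Blanc}
The abelian groups in $\GG_2$ are $\Z_k\times\Z_l$, $\Z_{2k}\times\Z_2^2$,
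$\Z_4^2\times\Z_2$, $\Z_3^3$ and $\Z_2^4$, where $k$ and $l$ are positive integers.
\end{theorem}

The general results available for arbitrary $n$ are necessary conditions. There
are sharp bounds for the ranks of abelian $p$-groups \cite{KZ}, and there is the
Jordan property, which Prokhorov and Shramov deduced from the boundedness of Fano
varieties, later proved by Birkar.

\begin{theorem}[{\cite[Theorem~4.2]{PS16}, \cite[Theorem~1.1]{Bi21}; see \cite[Corollary~3.13]{Go22}}]
\label{theorem:Jordan}
There is a constant $J=J(n)$ such that every group in $\GG_n$ has an abelian
subgroup of index at most $J$ that is generated by at most $n$ elements.
\end{theorem}

Theorem~\ref{theorem:Jordan} does not tell which extensions of a bounded group by
an abelian group occur. Uncountably many classes of finite groups are closed under
subgroups and quotients and satisfy its conclusion. So it leaves open whether
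Question~\ref{question:main} has a finite answer at all, and even whether
membership in $\GG_n$ is decidable for a fixed $n$.

In this paper we show that the answer is a finite table in every dimension. The
lines of the table have the following form.

\begin{definition}
\label{definition:pattern}
A \emph{pattern} is a group $\Lambda$ together with a chain of normal subgroups
$$
L_0\supseteq R_1\supseteq L_1\supseteq R_2\supseteq\ldots\supseteq R_m\supseteq L_m=1,
$$
where $L_0$ is finitely generated, abelian, and of finite index in $\Lambda$. The
\emph{rank} of the pattern is $\sum_j\rk(L_{j-1}/R_j)$. Its \emph{series} is the
class of all finite groups $G$ that admit a surjective homomorphism
$\pi\colon\Lambda\to G$ with $\pi(R_j)=\pi(L_j)$ for every $j$.
\end{definition}

\begin{example}
\label{example:easy}
If $R_j=L_j$ for all $j$, then the series consists of all finite quotients of
$\Lambda$. The class $\GG_1$ is obtained in this way from the infinite dihedral
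group, $\Z$, $\mathrm{A}_4$, $\mathrm{S}_4$ and $\mathrm{A}_5$. The first two
families in Theorem~\ref{theorem:Blanc} come from $\Z^2$ and $\Z\times\Z_2^2$.
\end{example}

\begin{example}
\label{example:icosahedral}
Put $\Lambda=\Z\times\SL_2(\F_5)$, and let $z$ be the central involution of
$\SL_2(\F_5)$. Put $L_0=R_1=\Z\times\langle z\rangle$, $L_1=\Z$ and $R_2=L_2=1$.
The series of this pattern consists of the quotients of the finite subgroups of
$\GL_2(\C)$ generated by the binary icosahedral group and scalars. Hence it is
contained in $\GG_2$. The condition $\pi(R_1)=\pi(L_1)$ matters here: one can see
from \cite{DoIs} that the quotient $\Z_4\times\SL_2(\F_5)$ of $\Lambda$ is not in
$\GG_2$.
\end{example}

Our main result is

\begin{theorem}
\label{theorem:main}
For every $n\ge 1$ there are finitely many patterns, each of rank at most $n$,
with the following property. A finite group acts faithfully on a rationally
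connected variety of dimension $n$ if and only if it belongs to the series of one
of these patterns.
\end{theorem}

A whole series can be realized over a single variety. We call a quasi-projective
variety rationally connected if its projective models are.

\begin{theorem}
\label{theorem:covers}
For every $n\ge 1$ there are finitely many smooth affine $n$-folds
$U_1,\ldots,U_s$ such that a finite group is in $\GG_n$ if and only if it is the
Galois group of a finite \'etale Galois cover of some $U_i$ with rationally
connected total space.
\end{theorem}

Theorem~\ref{theorem:main} has the following consequences.

\begin{corollary}
\label{corollary:presentations}
For every $n$ there are finitely many finite presentations, whose relators have
the form $w_0w_1^{k_1}\cdots w_t^{k_t}$ with fixed words $w_i$ and independent
integer parameters $k_i$, such that $\GG_n$ consists of the finite groups obtained
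from these presentations by choosing values of the parameters.
\end{corollary}

\begin{corollary}
\label{corollary:algorithm}
For every $n$ there is an algorithm that takes the multiplication table of a
finite group $G$ and decides whether $G\in\GG_n$, in time polynomial in $|G|$.
\end{corollary}

\begin{corollary}
\label{corollary:primes}
Let $\Delta$ be a finite group acting, not necessarily faithfully, on a lattice
$\Pi\ne 0$. Then the least dimension of a rationally connected variety with a
faithful action of $(\Pi/p\Pi)\rtimes\Delta$ is the same for all sufficiently
large primes $p$.
\end{corollary}

\begin{remark}
\label{remark:limits}
These results have three limitations. First, they are existence statements. We do
not compute the table for any new $n$, and we do not claim that one algorithm
works for all $n$. Second, the table contains all finite subgroups of $\Cr_n(\C)$,
but it does not single them out, because our construction preserves rational
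connectedness and not rationality. We do not know whether the finite subgroups of
$\Cr_n(\C)$ themselves form finitely many series. Third, groups are classified up
to isomorphism, and not up to conjugation as in \cite{ChSh}.
\end{remark}

Let us explain the idea of the proof. We have to show that one action of a large
group forces the existence of actions of all groups in some series. If the large
abelian subgroup lay in a torus acting on the variety, one could enlarge it inside
this torus. But there may be no such torus. For instance, take a fibration over
$\P^1$ with rationally connected fibers and a fiberwise action of a group $H$, and
pull it back by $t\mapsto t^k$. The group $\Z_k\times H$ acts on the total space,
which is rationally connected by \cite{GHS} and typically has no torus action. In
this example one changes the group by changing the variety.

We show that this can always be done. Suppose that $G$ acts on a rationally
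connected $n$-fold $X$. We split $X$ into a tower of equivariant fibrations, each
of which is toric or has a fiberwise action of bounded order. Then we write $X$ as
a Kummer cover of $X/A$, where $A$ is a suitable normal abelian subgroup of
bounded index. The radicands can be taken from a lattice of functions of bounded
rank, and the tower filters this lattice. We give a sufficient condition for
\emph{another} Kummer cover with radicands in this lattice to be rationally
connected. It involves only the graded pieces of the filtration, it holds for $X$,
and it translates into the equalities $\pi(R_j)=\pi(L_j)$. Finally, only finitely
many patterns arise in this way, so it is enough to keep one variety for each of
them.

The induction along Mori fiber spaces with bounded fibers is taken from
\cite{PS14} and \cite{PS16}. The principle that large abelian groups come from
tori appears, for klt singularities and Fano type varieties, in \cite{BFMS} and
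\cite{Mo21}; see also \cite{Go22}. What is added here is the converse
construction, which turns a necessary condition into an exact description.

The paper is organized as follows. Section~\ref{section:preliminaries} collects
known results. In Section~\ref{section:towers} we build the tower. In
Section~\ref{section:frames} we introduce the data, called frames, that produce
series of actions. In Section~\ref{section:bounded} we show that every action
comes from a frame of bounded size. In Section~\ref{section:series} we prove the
results stated above.

\section{Preliminaries}
\label{section:preliminaries}

A quantity is said to be \emph{bounded} if it is bounded in terms of $n$ only. A
finite group of birational self-maps can be regularized on a smooth projective
model, so we pass freely between actions on varieties and on function fields. All
fields contain $\C$, and all group actions are trivial on $\C$.

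Let $E/k$ be a finitely generated field extension. We call it \emph{rationally
connected} if $k$ is algebraically closed in $E$ and $\bar{k}E$ is the function
field of a rationally connected variety over $\bar{k}$. A variety dominated by a
rationally connected variety is rationally connected. Hence $E'/k$ is then
rationally connected for every intermediate field $E'$.

\begin{theorem}[{\cite[Corollary~1.3]{GHS}}]
\label{theorem:GHS}
If $k/\C$ and $E/k$ are rationally connected, then so is $E/\C$.
\end{theorem}

\begin{theorem}[{\cite[Corollary~1.3.3]{BCHM}, \cite{Pr21}, \cite[Theorem~1]{Zh06}}]
\label{theorem:MMP}
Let a finite group $G$ act on a rationally connected variety $X$ of positive
dimension. Then $X$ is $G$-birational to a $G$-Mori fiber space $X'\to Z$. In
particular, $\dim Z<\dim X$, and the geometric generic fiber is a Fano variety
with terminal singularities. This fiber is rationally connected.
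\end{theorem}

We use the boundedness of terminal Fano varieties in the following standard form.

\begin{theorem}[{\cite[Theorem~1.1]{Bi21}}]
\label{theorem:BAB}
There are positive integers $l$, $d$ and $D$, depending only on $n$, with the
following property. Let $Y$ be a terminal Fano variety of dimension at most $n$
over an algebraically closed field of characteristic zero. Then $-lK_Y$ is a very
ample Cartier divisor, one has $h^0(Y,-lK_Y)\le D$, and $Y$ is cut out
scheme-theoretically by forms of degree $d$ in the embedding given by $|-lK_Y|$.
\end{theorem}

A subgroup of a free abelian group is \emph{saturated} if the quotient is
torsion-free. Such an inclusion stays injective after tensoring with $\QZ$.

\begin{lemma}
\label{lemma:free}
Let $E/k$ be a finitely generated extension such that $k$ is algebraically closed
in $E$. Then $E^*/k^*$ is a free abelian group.
\end{lemma}

\begin{proof}
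It embeds into the group of Weil divisors of a normal projective model of $E$
over~$k$.
\end{proof}

Let $F$ be a field, and fix an algebraic closure $\bar{F}$. Every element of
$F^*\otimes\QZ$ can be written as $f\otimes\frac{1}{e}$. For a finite subgroup
$B\subset F^*\otimes\QZ$, let $F(B)\subset\bar{F}$ be the field generated over $F$
by the roots $f^{1/e}$ for all $f\otimes\frac{1}{e}\in B$. Since $F$ contains all
roots of unity, Kummer theory gives

\begin{theorem}
\label{theorem:Kummer}
The map $B\mapsto F(B)$ is a bijection, preserving inclusions in both directions,
between finite subgroups of $F^*\otimes\QZ$ and finite abelian extensions of $F$.
The group $\Gal(F(B)/F)$ is dual to $B$.
\end{theorem}

Note that $F^*\otimes\QZ=(F^*/\C^*)\otimes\QZ$, because $\C^*$ is divisible.

Let $\Gamma$ be a finite group. A \emph{$\Gamma$-lattice} is a free abelian group
of finite rank with an action of $\Gamma$.

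\begin{lemma}
\label{lemma:Zassenhaus}
Fix $\Gamma$ and $r$. Up to isomorphism, there are finitely many $\Gamma$-lattices
of rank at most $r$ equipped with a chain of saturated $\Gamma$-sublattices.
\end{lemma}

\begin{proof}
Without the chain this is the Jordan--Zassenhaus theorem
\cite[Theorem~24.1]{CuRe}. In general, use induction on the length of the chain.
Let $L'\subset L$ be its smallest non-zero term. The object is determined by $L'$,
by the lattice $L/L'$ with its chain, and by a class in
$\mathrm{Ext}^1_{\Z[\Gamma]}(L/L',L')=H^1(\Gamma,\Hom(L/L',L'))$. The latter group
is finite.
\end{proof}

\section{Towers}
\label{section:towers}

Let $G$ be a finite group acting on a field $E$, and let $k\subset E$ be a
$G$-invariant subfield.

\begin{definition}
\label{definition:steps}
The extension $E/k$ is \emph{$c$-small} if the elements of $G$ that act trivially
on $k$ induce a group of at most $c$ automorphisms of $E$. It is \emph{toric} if
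$E=k(u_1,\ldots,u_a)$, where the $u_i$ are algebraically independent over $k$, and
the subgroup of $E^*$ generated by $k^*$ and $u_1,\ldots,u_a$ is $G$-invariant.
\end{definition}

The purpose of this section is to prove

\begin{theorem}
\label{theorem:tower}
There is a constant $c=c(n)$ with the following property. Let $G$ be a finite
group acting on a rationally connected extension $K/\C$ of transcendence degree at
most $n$. Then there is a chain of $G$-invariant subfields
$$
\C=K_0\subsetneq K_1\subsetneq\ldots\subsetneq K_m=K
$$
such that every $K_j/K_{j-1}$ is rationally connected, and is $c$-small or toric.
\end{theorem}

Note that $m\le n$, since $K_{j-1}$ is algebraically closed in $K_j$. We start
with one Fano fibration.

\begin{lemma}
\label{lemma:Fano}
There is a constant $c=c(n)$ with the following property. Let $Y$ be a projective
variety over a field $k$ such that $Y_{\bar{k}}$ is a terminal Fano variety of
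dimension at most $n$. Let a finite group $G$ act faithfully on the scheme $Y$,
compatibly with an action on $k$. Then there is a $G$-invariant field
$k\subseteq E\subseteq k(Y)$ such that $E/k$ is $c$-small and $k(Y)/E$ is toric.
\end{lemma}

\begin{proof}
Take $l$, $d$ and $D$ from Theorem~\ref{theorem:BAB}. Put $V=H^0(Y,-lK_Y)$, and let
$I_d\subset\mathrm{Sym}^d(V)$ be the space of forms that vanish on $Y$. The group
$G$ acts on $V$ semi-linearly and preserves $I_d$. Let $H\subset G$ be the kernel
of the action on $k$. Then $H$ embeds into $\GL(V)$.

By Jordan's theorem for $\GL_D$, the group $H$ has a normal abelian subgroup $H_0$
of bounded index $e$. Let $H_1$ be the subgroup generated by the $e$-th powers of
all elements of $H$. Then $H_1\subseteq H_0$, and $H_1$ is normal in $G$. The index
of $H_1$ in $H$ is at most $e^{D+1}$, because $H_0$ is generated by at most $D$
elements.

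Since $k\supseteq\C$, the space $V$ is a sum $V_1\oplus\ldots\oplus V_s$ of weight
spaces of $H_1$ with distinct characters. The group $G$ permutes them. Consider
the torus $\mathbb{G}_m^s$ over $k$ whose $i$-th factor scales $V_i$. It contains
$H_1$, and $G$ acts on its character lattice $\Z^s$ by permutations.

Put $h=\dim I_d$. Let $w\in\bigwedge^h\mathrm{Sym}^d(V)$ be the Pl\"ucker vector of
$I_d$, and decompose it into weight vectors of $\mathbb{G}_m^s$. Let
$\Xi_0\subseteq\Z^s$ be the subgroup generated by the differences of the weights
that occur, and let $\Xi_1$ be its saturation. Both are $G$-invariant. The numbers
$s$, $d$ and $h$ are bounded, so there are only boundedly many possibilities for
$\Xi_0$. Hence the index of $\Xi_0$ in $\Xi_1$ is bounded.

An element of $\mathbb{G}_m^s$ preserves $I_d$ if and only if all characters in
$\Xi_0$ are trivial on it. Let $T\subseteq\mathbb{G}_m^s$ be the subtorus on which
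all characters in $\Xi_1$ are trivial. Then $T$ preserves $Y$. Since $H_1$
preserves $I_d$, the group $H_2=H_1\cap T(k)$ has bounded index in $H_1$, and hence
in $H$.

Put $\Xi=\Z^s/\Xi_1$. The homogeneous coordinate ring of $Y$ is a domain graded by
$\Z\times\Xi$, and $G$ permutes its graded pieces. Let $S\subset k(Y)^*$ be the
group of ratios $x/y$, where $x$ and $y$ are non-zero bihomogeneous elements of the
same degree in $\Z$. Taking weights gives a homomorphism $S\to\Xi$. Its kernel
together with $0$ is a field $E\supseteq k$. Both $S$ and $E$ are $G$-invariant.
The group $H_2$ acts trivially on $E$, so $E/k$ is $c$-small for a bounded $c$.

The group $S/E^*$ is free abelian of finite rank. Let $u_1,\ldots,u_a\in S$
represent its basis. The set $S$ generates the field $k(Y)$, because $V$ has a
basis of weight vectors. Thus $k(Y)=E(u_1,\ldots,u_a)$. Clearing denominators, we
see that elements of $S$ with distinct weights are linearly independent over $E$.
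So the $u_i$ are algebraically independent over $E$, and $k(Y)/E$ is toric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:tower}]
Take $c$ from Lemma~\ref{lemma:Fano}. We may assume that $G$ acts faithfully and
that $K\ne\C$. By Theorem~\ref{theorem:MMP}, the field $K$ is the function field of
a $G$-Mori fiber space $X'\to Z$. Put $k=\C(Z)$. The extension $k/\C$ is rationally
connected and has smaller transcendence degree. By induction it has a chain as
required.

Apply Lemma~\ref{lemma:Fano} to the generic fiber of $X'\to Z$. We obtain
$k\subseteq E\subseteq K$. The extension $E/k$ is rationally connected, because
$K/k$ is. The extension $K/E$ is purely transcendental. It remains to append $E$
and $K$ to the chain and to delete repetitions.
\end{proof}

\section{Frames}
\label{section:frames}

Let $F/\C$ be a finitely generated extension of transcendence degree $n$, and let
$$
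\C=F_0\subsetneq F_1\subsetneq\ldots\subsetneq F_m=F
$$
be a chain of subfields, each algebraically closed in the next one. Let
$\bar{F}_j$ be the algebraic closure of $F_j$ in $\bar{F}$. Put
$W_j=F_j^*/\C^*$, $W=W_m$ and $Q_j=W_j/W_{j-1}$. By Lemma~\ref{lemma:free}, these
groups are free abelian. Hence the sequences
$$
0\longrightarrow W_{j-1}\otimes\QZ\longrightarrow W_j\otimes\QZ
\longrightarrow Q_j\otimes\QZ\longrightarrow 0
$$
are exact. For a finite subgroup $B\subset W\otimes\QZ$, put
$$
B_j=B\cap\big(W_j\otimes\QZ\big),\qquad
\gr_jB=B_j/B_{j-1}\subset Q_j\otimes\QZ.
$$

Let $P\subset Q_j\otimes\QZ$ be a finite subgroup. Choose a finite subgroup
$\tilde{P}\subset W_j\otimes\QZ$ that maps onto $P$, and put
$$
\Omega_j(P)=\bar{F}_{j-1}\cdot F_j(\tilde{P}).
$$
This field does not depend on $\tilde{P}$, because $\bar{F}_{j-1}$ contains all
roots of elements of $F_{j-1}$. If $P'\subseteq P$, then
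$\Omega_j(P')\subseteq\Omega_j(P)$.

\begin{lemma}
\label{lemma:criterion}
Let $B\subset W\otimes\QZ$ be a finite subgroup. Suppose that the extension
$\Omega_j(\gr_jB)/\bar{F}_{j-1}$ is rationally connected for every $j$. Then
$F(B)/\C$ is rationally connected.
\end{lemma}

\begin{proof}
Let $E$ be the algebraic closure of $F_{j-1}$ in $F_j(B_j)$. The fields $F_j$ and
$\bar{F}_{j-1}$ are linearly disjoint over $F_{j-1}$, so restriction gives an
isomorphism
$$
\Gal\big(\bar{F}_{j-1}F_j/F_j\big)\cong\Gal\big(\bar{F}_{j-1}/F_{j-1}\big).
$$
The extension $EF_j/F_j$ is finite and abelian, since it is contained in
$F_j(B_j)$. Hence so is $E/F_{j-1}$, and $E=F_{j-1}(B')$ for a finite subgroup
$B'\subset W_{j-1}\otimes\QZ$. We have $F_j(B')\subseteq F_j(B_j)$, which gives
$B'\subseteq B_{j-1}$ by Theorem~\ref{theorem:Kummer}. Thus
$E=F_{j-1}(B_{j-1})$.

We also have $\bar{F}_{j-1}\cdot F_j(B_j)=\Omega_j(\gr_jB)$. Therefore, the
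extension $F_j(B_j)/F_{j-1}(B_{j-1})$ is rationally connected for every $j$. Now
apply Theorem~\ref{theorem:GHS} repeatedly.
\end{proof}

Let $M\subset W$ be a finitely generated subgroup. Put $M_j=M\cap W_j$ and
$V_j=M_j/M_{j-1}\subset Q_j$. We say that $M$ is \emph{adapted} if $V_j$ is
saturated in $Q_j$ for every $j$.

\begin{lemma}
\label{lemma:adapted}
If $M$ is adapted, then $M\otimes\QZ$ embeds into $W\otimes\QZ$, and
$$
\big(M\otimes\QZ\big)\cap\big(W_j\otimes\QZ\big)=M_j\otimes\QZ .
$$
\end{lemma}

\begin{proof}
Suppose that $b\in M_i\otimes\QZ$ maps into $W_j\otimes\QZ$, where $j<i$. Its image
in $Q_i\otimes\QZ$ vanishes. Since $V_i$ is saturated, so does its image in
$V_i\otimes\QZ$. Hence $b\in M_{i-1}\otimes\QZ$. Repeating this, we get
$b\in M_j\otimes\QZ$. The case $j=0$ gives injectivity.
\end{proof}

Let $\Gamma\subset\Aut(F/\C)$ be a finite group that preserves every $F_j$.

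\begin{lemma}
\label{lemma:enlarge}
Every $\Gamma$-invariant subgroup $M\subset W$ of finite rank $r$ is contained in
an adapted $\Gamma$-invariant subgroup of rank at most $r(1+|\Gamma|)^m$.
\end{lemma}

\begin{proof}
We enlarge $M$ for $j=m,m-1,\ldots,1$ in turn. The saturation $V_j^+$ of $V_j$ in
the free abelian group $Q_j$ is a $\Gamma$-lattice of rank at most $\rk(M)$. Lift a
basis of $V_j^+$ to $W_j$, and add to $M$ the $\Gamma$-orbits of these lifts. This
multiplies the rank by at most $1+|\Gamma|$ and replaces $V_j$ by $V_j^+$. It does
not change $V_i$ for $i>j$, since the new generators lie in $W_j$.
\end{proof}

\begin{definition}
\label{definition:frame}
A \emph{frame} of dimension $n$ consists of a chain $F_0\subset\ldots\subset F_m$
and a group $\Gamma$ as above, an adapted $\Gamma$-invariant subgroup $M\subset W$,
and $\Gamma$-invariant subgroups $P_j\subseteq V_j\otimes\QZ$, such that for every
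$j$ the following conditions hold:
\begin{itemize}
\item[(i)] either $P_j$ is finite, or $P_j=V_j'\otimes\QZ$ for a saturated
$\Gamma$-sublattice $V_j'\subseteq V_j$ whose rank is the transcendence degree of
$F_j/F_{j-1}$;
\item[(ii)] the extension $\Omega_j(P)/\bar{F}_{j-1}$ is rationally connected for
every finite subgroup $P\subseteq P_j$.
\end{itemize}
The \emph{size} of the frame is the maximum of $|\Gamma|$, $\rk(M)$, and the orders
of those $P_j$ that are finite.
\end{definition}

Fix a frame. Let us attach to it an affine variety and a pattern.

Let $f_1,\ldots,f_r\in F^*$ represent a basis of $M$. Choose a smooth affine
variety $U^\sharp$ with function field $F$, on which $\Gamma$ acts regularly and
freely, and on which all $f_i$ are regular and invertible. Put $U=U^\sharp/\Gamma$.
Every element of $\Gamma$ sends $f_i$ to a constant multiple of a Laurent monomial
in $f_1,\ldots,f_r$, and this expression is unique. The same formulas define an
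action of $\Gamma$ on the variety $\T=(\C^*)^r$, and the morphism
$$
(f_1,\ldots,f_r)\colon U^\sharp\longrightarrow\T
$$
is $\Gamma$-equivariant.

Let $\Lambda$ be the group of pairs $(\gamma,\tilde{\gamma})$, where
$\gamma\in\Gamma$, and $\tilde{\gamma}$ is a lift of the action of $\gamma$ on $\T$
to the universal cover $\C^r$. There is an exact sequence
\begin{equation}
\label{equation:Lambda}
1\longrightarrow L\longrightarrow\Lambda\longrightarrow\Gamma\longrightarrow 1,
\end{equation}
where $L=\pi_1(\T)=\Hom(M,\Z)$ as a $\Gamma$-lattice. We write $L$ additively and
identify $M\otimes\QZ$ with $\Hom(L,\QZ)$.

Let $L_j\subseteq L$ be the annihilator of $M_j$. Then $L_0=L$, $L_m=0$ and
$L_{j-1}/L_j=\Hom(V_j,\Z)$. So every element of $L_{j-1}$ gives a homomorphism
$V_j\otimes\QZ\to\QZ$. Let $R_j\subseteq L_{j-1}$ be the annihilator of $P_j$. All
these subgroups are $\Gamma$-invariant, and hence normal in $\Lambda$. They define
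the \emph{pattern of the frame}.

If $P_j$ is finite, then $R_j$ has index $|P_j|$ in $L_{j-1}$. Otherwise $R_j$ is
saturated in $L$, and $L_{j-1}/R_j=\Hom(V_j',\Z)$. So the pattern has rank at most
$n$. In both cases, $P_j$ is the annihilator of $R_j/L_j$ in $V_j\otimes\QZ$.

Let $N\subseteq L$ be a $\Gamma$-invariant subgroup of finite index, and let
$B\subset M\otimes\QZ$ be its annihilator. This sets up a bijection between such
subgroups $N$ and finite $\Gamma$-invariant subgroups $B$.

\begin{lemma}
\label{lemma:Galois}
The field $F(B)$ is the function field of a finite \'etale Galois cover of $U$ with
Galois group $\Lambda/N$.
\end{lemma}

\begin{proof}
Put $\T_N=\C^r/N$ and $U_N=U^\sharp\times_{\T}\T_N$. The cover $\T_N\to\T$ has
degree $|L/N|=|B|$, and it is obtained by extracting the roots of monomials
prescribed by $B$. By Lemma~\ref{lemma:adapted} and Theorem~\ref{theorem:Kummer},
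one has $[F(B):F]=|B|$. Hence $U_N$ is irreducible, and its function field is
$F(B)$. The group $\Lambda/N$ acts on $U_N$ through the pairs
$(\gamma,\tilde{\gamma})$. This action is free, and its quotient is $U$.
\end{proof}

\begin{lemma}
\label{lemma:duality}
One has $\gr_jB\subseteq P_j$ if and only if $R_j\subseteq N+L_j$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:adapted}, we have $B_j=B\cap(M_j\otimes\QZ)$. This is the
annihilator of $N+L_j$. Since $N+L_j$ has finite index in $L$, it is in turn the
annihilator of $B_j$. Thus $R_j\subseteq N+L_j$ if and only if $R_j$ annihilates
$B_j$. As $R_j\subseteq L_{j-1}$, the latter means that $R_j/L_j$ annihilates
$\gr_jB$, that is, $\gr_jB\subseteq P_j$.
\end{proof}

\begin{theorem}
\label{theorem:realization}
Every group in the series of the pattern of a frame is the Galois group of a finite
\'etale Galois cover of $U$ with rationally connected total space. In particular,
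it belongs to $\GG_n$.
\end{theorem}

\begin{proof}
Let $\pi\colon\Lambda\to G$ be as in Definition~\ref{definition:pattern}. Put
$N=L\cap\ker(\pi)$, and let $B$ be the annihilator of $N$. If $x\in R_j$, then
$\pi(x)=\pi(y)$ for some $y\in L_j$, so $x-y\in N$. Thus $R_j\subseteq N+L_j$, and
$\gr_jB\subseteq P_j$ by Lemma~\ref{lemma:duality}.

It follows from condition~(ii) and Lemma~\ref{lemma:criterion} that $F(B)/\C$ is
rationally connected. So the cover $U_N$ from Lemma~\ref{lemma:Galois} is
rationally connected. Its quotient by $\ker(\pi)/N$ is the required cover.
\end{proof}

\begin{lemma}
\label{lemma:finiteness}
For fixed $n$ and $e$, the patterns of frames of dimension $n$ and size at most $e$
fall into finitely many isomorphism classes.
\end{lemma}

\begin{proof}
We have $m\le n$, and there are finitely many possibilities for $\Gamma$. The
subgroups $L_j$, together with those $R_j$ for which $P_j$ is infinite, form a
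chain of saturated $\Gamma$-sublattices in $L$. By Lemma~\ref{lemma:Zassenhaus},
there are finitely many possibilities for $L$ with this chain. Each of the
remaining subgroups $R_j$ has index at most $e$ in $L_{j-1}$, which leaves finitely
many choices. Finally, the extension \eqref{equation:Lambda} is determined by a
class in the finite group $H^2(\Gamma,L)$.
\end{proof}

\section{Frames of bounded size}
\label{section:bounded}

The purpose of this section is to prove

\begin{theorem}
\label{theorem:bounded}
There is a constant $e=e(n)$ such that every group in $\GG_n$ belongs to the series
of the pattern of a frame of dimension $n$ and size at most $e$.
\end{theorem}

Let $G$ be a finite group acting faithfully on a rationally connected $n$-fold, and
let $K$ be the function field of this $n$-fold. Choose a chain
$K_0\subset\ldots\subset K_m$ as in Theorem~\ref{theorem:tower}. Call an index $j$
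\emph{toric} if $K_j/K_{j-1}$ is toric, and \emph{small} otherwise. For a toric
$j$, let $S_j\subset K_j^*$ be the $G$-invariant subgroup given by
Definition~\ref{definition:steps}. The quotient $S_j/K_{j-1}^*$ is a lattice whose
rank is the transcendence degree of $K_j/K_{j-1}$.

\begin{lemma}
\label{lemma:A}
There is a normal abelian subgroup $A\subseteq G$ of bounded index that is generated
by at most $n$ elements and acts trivially on all lattices $S_j/K_{j-1}^*$.
\end{lemma}

\begin{proof}
The direct sum of these lattices has rank at most $n$. By Minkowski's theorem, the
group $G$ acts on it through a group of bounded order. Intersect the kernel of this
action with all conjugates of the subgroup given by Theorem~\ref{theorem:Jordan}.
\end{proof}

Put $\Gamma=G/A$, $F=K^A$ and $F_j=K_j^A$. Then $\Gamma$ acts faithfully on $F$ and
preserves every $F_j$. Since $K_{j-1}$ is algebraically closed in $K_j$, the field
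$F_{j-1}$ is algebraically closed in $F_j$. So we may use the notation of
Section~\ref{section:frames}, with $K\subset\bar{F}$. Note that $\bar{F}_j$ is an
algebraic closure of $K_j$.

By Theorem~\ref{theorem:Kummer}, we have $K=F(B)$ for a finite subgroup
$B\subset W\otimes\QZ$. This subgroup is dual to $A$, so it is generated by at most
$n$ elements. It is $\Gamma$-invariant, because $K$ is Galois over $F^\Gamma=K^G$.

Let $A_j=\Gal(K_j/F_j)$ be the image of $A$ in $\Aut(K_j)$, and let $A_j'$ be the
kernel of the surjection $A_j\to A_{j-1}$.

\begin{lemma}
\label{lemma:Kj}
One has $K_j=F_j(B_j)$ and $|\gr_jB|=|A_j'|$.
\end{lemma}

\begin{proof}
The extension $K_j/F_j$ is abelian, so $K_j=F_j(B')$ for some
$B'\subset W_j\otimes\QZ$. Since $F(B')\subseteq K$, we have $B'\subseteq B_j$.
Conversely, the subfield $F_j(B_j)\subseteq K$ is algebraic over $F_j$, and $K_j$
is algebraically closed in $K$. Thus $F_j(B_j)=K_j$. This gives $|B_j|=|A_j|$ for
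every $j$, and the second assertion follows.
\end{proof}

\begin{lemma}
\label{lemma:small}
Suppose that $j$ is small. Put $P_j=\gr_jB$. Then $|P_j|\le c$, and $P_j$ satisfies
condition~(ii) of Definition~\ref{definition:frame}.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:Kj}, we have $|P_j|=|A_j'|\le c$ and
$\Omega_j(P_j)=\bar{F}_{j-1}K_j$. The latter field is rationally connected over
$\bar{F}_{j-1}$ by Theorem~\ref{theorem:tower}. Hence so are its subfields
$\Omega_j(P)$ for $P\subseteq P_j$.
\end{proof}

Suppose now that $j$ is toric.

\begin{lemma}
\label{lemma:Hilbert}
For every $s\in S_j$ there is $w\in K_{j-1}^*$ such that $A$ acts on $ws$ by a
character. If $s$ is fixed by $A_j'$, then this character can be chosen to be
trivial.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:A}, the map $g\mapsto g(s)/s$ is a cocycle of $A_j$ with values
in $K_{j-1}^*$. The group $A_j'$ acts trivially on $K_{j-1}$, so the restriction of
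this cocycle to $A_j'$ is a homomorphism to the group of roots of unity. Since
$A_j$ is abelian, it extends to a character $\chi\colon A_j\to\C^*$. We take
$\chi=1$ if $s$ is fixed by $A_j'$.

The cocycle $g\mapsto\chi(g)^{-1}g(s)/s$ is trivial on $A_j'$. Therefore, it comes
from a cocycle of $A_{j-1}=\Gal(K_{j-1}/F_{j-1})$. By Hilbert's Theorem~90, it has
the form $g\mapsto w/g(w)$ for some $w\in K_{j-1}^*$. Then $g(ws)=\chi(g)ws$.
\end{proof}

Put $V_j'=(S_j\cap F_j^*)/F_{j-1}^*\subset Q_j$. This subgroup is
$\Gamma$-invariant.

\begin{lemma}
\label{lemma:toric}
The group $V_j'$ is saturated in $Q_j$, and its rank is the transcendence degree of
$F_j/F_{j-1}$. The group $P_j=V_j'\otimes\QZ$ contains $\gr_jB$ and satisfies
condition~(ii) of Definition~\ref{definition:frame}.
\end{lemma}

\begin{proof}
Let $u_1,\ldots,u_a\in S_j$ represent a basis of $S_j/K_{j-1}^*$. By
Lemma~\ref{lemma:Hilbert}, we may assume that $A$ acts on each $u_i$ by a
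character. The group $S_j$ is the group of units of the factorial ring
$K_{j-1}[u_1^{\pm 1},\ldots,u_a^{\pm 1}]$, whose field of fractions is $K_j$. So an
element of $K_j^*$ lies in $S_j$ as soon as a positive power of it does. Hence
$V_j'$ is saturated.

By Lemma~\ref{lemma:Hilbert}, the natural injection $V_j'\to S_j/K_{j-1}^*$
identifies $V_j'$ with the lattice of $A_j'$-invariant monomials in
$u_1,\ldots,u_a$. This lattice has rank $a$. Let $v_1,\ldots,v_a\in S_j\cap F_j^*$
represent a basis of $V_j'$. The group $A_j'$ fixes $K_{j-1}$ and acts diagonally
on the $u_i$, so its field of invariants is generated over $K_{j-1}$ by invariant
monomials. By Galois theory, we get
$$
K_{j-1}F_j=K_j^{A_j'}=K_{j-1}(v_1,\ldots,v_a).
$$
Thus, for every finite subgroup $P\subset P_j$, there is $t\ge 1$ such that
$$
\Omega_j(P)\subseteq\bar{F}_{j-1}\big(v_1^{1/t},\ldots,v_a^{1/t}\big).
$$
The field on the right is purely transcendental over $\bar{F}_{j-1}$. This proves
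condition~(ii).

Put $q=|A|$. Then $u_i^q\in S_j\cap F_j^*$. Since
$K_j=K_{j-1}(u_1,\ldots,u_a)$, it follows from Lemma~\ref{lemma:Kj} and
Theorem~\ref{theorem:Kummer} that $B_j$ is generated by $B_{j-1}$ and the elements
$u_i^q\otimes\frac{1}{q}$. Hence $\gr_jB\subseteq P_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:bounded}]
Choose generators $b_i\otimes\frac{1}{e_i}$ of the group $B$, where $b_i\in W$ and
$1\le i\le n$. For every toric $j$, lift a basis of $V_j'$ to $W_j$. The
$\Gamma$-orbits of the elements $b_i$ and of these lifts generate a subgroup of $W$
of rank at most $2n|\Gamma|$. By Lemma~\ref{lemma:enlarge}, it is contained in an
adapted $\Gamma$-invariant subgroup $M$ with
$$
\rk(M)\le 2n|\Gamma|\big(1+|\Gamma|\big)^n.
$$

By construction, we have $B\subset M\otimes\QZ$. So
$\gr_jB\subseteq V_j\otimes\QZ$ by Lemma~\ref{lemma:adapted}. We also have
$V_j'\subseteq V_j$ for every toric $j$. Hence, by Lemmas~\ref{lemma:small}
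and~\ref{lemma:toric}, the data $(F_j,\Gamma,M,P_j)$ form a frame of bounded size,
and $\gr_jB\subseteq P_j$ for all $j$.

Let $N\subseteq L$ be the annihilator of $B$. By Lemma~\ref{lemma:Galois}, we have
$$
G=\Gal\big(K/K^G\big)=\Gal\big(F(B)/F^\Gamma\big)\cong\Lambda/N.
$$
By Lemma~\ref{lemma:duality}, the subgroups $R_j$ and $L_j$ have the same image in
$\Lambda/N$. So $G$ belongs to the series of the pattern of this frame.
\end{proof}

\section{Series}
\label{section:series}

\begin{proof}[Proof of Theorems~\ref{theorem:main} and~\ref{theorem:covers}]
Take $e$ from Theorem~\ref{theorem:bounded}. By Lemma~\ref{lemma:finiteness}, the
frames of dimension $n$ and size at most $e$ have only finitely many patterns up to
isomorphism. For each of these patterns choose one frame that gives it, and let
$U_1,\ldots,U_s$ be the affine varieties attached to the chosen frames.

The series of a pattern depends only on its isomorphism class. So every group in
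$\GG_n$ lies in the series of one of the chosen frames by
Theorem~\ref{theorem:bounded}. By Theorem~\ref{theorem:realization}, every group in
such a series is the Galois group of a rationally connected \'etale cover of the
corresponding $U_i$. Every such Galois group is in $\GG_n$. Hence the three classes
of groups coincide.
\end{proof}

From now on we consider only the patterns chosen in this proof. For each of them,
the group $L=L_0$ is a lattice, and $\Lambda$ is finitely presented. We fix a finite
presentation of $\Lambda$, and finite sets of words that generate the subgroups
$L_j$ and $R_j$.

\begin{proof}[Proof of Corollary~\ref{corollary:presentations}]
Fix a pattern and a subgroup $\Gamma'\subseteq\Gamma=\Lambda/L$. Let
$a_1,\ldots,a_r$ be a basis of $L$. For every $\gamma\in\Gamma'$, fix a lift
$\lambda_\gamma\in\Lambda$. Add to the presentation of $\Lambda$ the following
relators, each with its own parameters:
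\begin{itemize}
\item the relator $\rho\, y_1^{k_1}\cdots y_t^{k_t}$ for every $j$ and every chosen
generator $\rho$ of $R_j$, where $y_1,\ldots,y_t$ are the chosen generators of
$L_j$;
\item $r$ relators of the form $a_1^{k_1}\cdots a_r^{k_r}$;
\item the relator $\lambda_\gamma\, a_1^{k_1}\cdots a_r^{k_r}$ for every
$\gamma\in\Gamma'$.
\end{itemize}
Because of the relators of the first kind, every finite group with such a
presentation lies in the series of the pattern.

Conversely, let $\pi\colon\Lambda\to G$ be as in
Definition~\ref{definition:pattern}, and let $\Gamma'$ be the image of $\ker(\pi)$
in $\Gamma$. One can choose the parameters so that all relators lie in $\ker(\pi)$,
and those of the second kind generate $L\cap\ker(\pi)$. Then the relators generate
$\ker(\pi)$, and we get a presentation of $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:algorithm}]
For each of the finitely many patterns, run through all maps from the fixed
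generating set of $\Lambda$ to $G$. Check whether the map respects the relations,
whether its image generates $G$, and whether the words chosen for $R_j$ and for
$L_j$ generate the same subgroup for every $j$. The number of maps and the time
needed for each check are polynomial in $|G|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:primes}]
Put $G_p=(\Pi/p\Pi)\rtimes\Delta$. This group acts faithfully on the product of the
torus $\Pi\otimes\C^*$ and the regular representation of $\Delta$. So the least
dimension in question is bounded independently of $p$. Let $n$ be the smallest
value that it takes infinitely often. We must show that $G_q\in\GG_n$ for all large
primes $q$.

By Theorem~\ref{theorem:main}, there is one pattern with surjections
$\pi_p\colon\Lambda\to G_p$ as in Definition~\ref{definition:pattern} for
infinitely many $p$. Fix one such prime $p>2$ that divides neither $|\Delta|$, nor
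$|\Gamma|$, nor the orders of the finite groups among the $L_{j-1}/R_j$. Let
$\phi\colon\Lambda\to\Delta$ be induced by $\pi_p$. Then $\phi(R_j)=\phi(L_j)$.

The abelian group $\pi_p(L)$ has index prime to $p$ in $G_p$, so its $p$-primary
part is $\Pi/p\Pi$. Hence $\phi(L)$ acts trivially on $\Pi/p\Pi$, and therefore on
$\Pi$, since $p>2$. Thus $\Pi$ is a $\Gamma$-lattice. We get an equivariant
surjection $L\to\Pi/p\Pi$ under which $R_j$ and $L_j$ have the same image.

Put $\Theta=\bigoplus_j L_{j-1}/R_j$. Since $p\nmid|\Gamma|$, we see that
$\Pi/p\Pi$ is a direct summand of $\Theta/p\Theta$. Comparing Brauer characters, we
conclude that $\Pi\otimes\Q$ is a direct summand of $\Theta\otimes\Q$. Choose an
equivariant splitting of the chain in $L\otimes\Q$. It gives an equivariant
surjection $\psi\colon L\otimes\Q\to\Pi\otimes\Q$ that vanishes on the summands
corresponding to the factors $R_j/L_j$. Then
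$\psi(R_j\otimes\Q)=\psi(L_j\otimes\Q)$. After scaling, we may assume that
$\psi(L)\subseteq\Pi$.

Let $q$ be a sufficiently large prime. Then the reduction
$\psi_q\colon L\to\Pi/q\Pi$ is surjective, and $\psi_q(R_j)=\psi_q(L_j)$. Put
$N=\ker(\psi_q)\cap\ker(\phi)$. The group $L/N$ is the product of the groups
$\Pi/q\Pi$ and $\phi(L)$, whose orders are coprime. So $R_j$ and $L_j$ have the same
image in $L/N$, and $\Lambda/N\in\GG_n$.

By the Schur--Zassenhaus theorem, we have
$\Lambda/N\cong(\Pi/q\Pi)\rtimes\Delta'$, where the group
$\Delta'=\Lambda/(L\cap\ker(\phi))$ acts through its quotient $\Delta$. Hence $G_q$
is a quotient of $\Lambda/N$, and $G_q\in\GG_n$.
\end{proof}

\end{document}
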